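# Gabrielov's rank theorem in every characteristic, and the classes of power series for which it holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gabrielov's rank theorem for convergent power series over a valued field of any characteristic. More generally, over any field, a class of power series satisfies the rank theorem if and only if it is closed under Weierstrass division and blowing down. We show that Weierstrass division alone is not enough. The proof rests on an Eisenstein theorem for expansions along divisorial valuations.

## 1. Introduction

### Definitions

Let $k$ be a field. A **class** $W$ over $k$ consists of $k$-algebras $k[x]\subset W(x)\subset k[[x]]$, one for each tuple $x=(x_1,\dots,x_n)$. It must be closed under substitution of series without constant term, under division by a coordinate, and under the implicit function theorem. It is a **Weierstrass class** if it is also closed under Weierstrass division. It is **closed under blowing down** if, for $n\ge2$ and $f\in k[[x]]$,
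$$f(x_1,\dots,x_{n-1},x_1x_n)\in W\ \Longrightarrow\ f\in W. \tag{BD}$$

A **map in $W$** is a tuple $\varphi\in W(u)^n$ with $\varphi(0)=0$. Put
$$I_\varphi=\{f\in W(x): f\circ\varphi=0\},\qquad \hat I_\varphi=\{f\in k[[x]]: f\circ\varphi=0\}.$$
Let $\kappa$ be the residue field of the valuation $\operatorname{ord}_u$ on $k(\varphi_1,\dots,\varphi_n)$. The ranks of $\varphi$ are
$$r_1=1+\operatorname{trdeg}_k\kappa,\qquad r_2=\dim k[[x]]/\hat I_\varphi,\qquad r_3=\dim W(x)/I_\varphi,$$
with $r_1=0$ if $\varphi=0$. The number $r_1$ is Spivakovsky's geometric rank. In characteristic zero it is the generic rank of the Jacobian matrix [Ro09]. Abhyankar's inequality gives $r_1\le r_2$. We call $\varphi$ **regular** if $r_1=r_2$.

### Previous results

Gabrielov [Ga] proved that a regular complex analytic map satisfies $\hat I_\varphi=I_\varphi\,\mathbb C[[x]]$, and hence $r_2=r_3$. Other proofs are due to Tougeron [To] and to Belotto da Silva, Curmi and Rond [BCR1].

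The strongest previous result is [BCR2]. It proves the theorem for Weierstrass classes over uncountable algebraically closed fields of characteristic zero that satisfy three more axioms: (BD), an axiom on generic hyperplane sections, and "temperateness". It deduces the theorem for convergent series over complete valued fields of characteristic zero.

In positive characteristic, Rond [Ro09] treated maps with $r_1=n$, the two-dimensional case, and maps given by algebraic series. Two problems remained.

1. Does Gabrielov's theorem hold in positive characteristic? This is posed in the introduction of [Ro09].
2. For which families of power series rings does it hold? This is [BCR1, Problem 1.8(1)].

A positive answer to the first was announced in the 2007 preprint [Ro07]. Its author subsequently listed the problem as open in [Ro09], and the later results [BCR1, BCR2] are confined to characteristic zero. We use nothing from [Ro07].

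### New results

**Theorem A.** *For a class $W$ over any field $k$, the following are equivalent.*

* (a) *$W$ is a Weierstrass class satisfying* (BD).
* (b) *Every regular map $\varphi$ in $W$ satisfies $\hat I_\varphi=I_\varphi\,k[[x]]$.*
* (c) *If $\varphi$ is a regular map in $W$, $f\in k[[x]]$ and $f\circ\varphi\in W$, then $f\circ\varphi=g\circ\varphi$ for some $g\in W(x)$.*

*When these hold, $r_1=r_2$ implies $r_2=r_3$.*

This removes all the hypotheses on the field in [BCR2], and two of its three axioms. Theorem 7.1 extends (b) to maps defined on singular germs over algebraically closed fields.

Let $\Lambda$ be a domain. Call a series $f$ over $\operatorname{Frac}\Lambda$ **$\Lambda$-bounded** if $hf(hx)\in\Lambda[[x]]$ for some nonzero $h\in\Lambda$.

**Corollary B.** *Statements* (b) *and* (c) *hold for convergent series over any valued field, of any characteristic. They also hold for $\Lambda$-bounded series over any domain $\Lambda$, for instance $\mathbb Z$.*

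**Theorem C.** *There is a Weierstrass class of convergent complex series containing a map with $r_1=r_2=2$ and $r_3=3$.*

### Method

The key idea comes from Rond [Ro13, §§5 and 7], who builds on Gabrielov and Tougeron. When an element algebraic over a power series ring is expanded along a valuation, its denominators grow only linearly. This Eisenstein property lets convergence spread along an exceptional divisor.

The proofs in [BCR1, BCR2] pass from one divisor to the next by the Abhyankar–Jung theorem, which fails in positive characteristic. We work instead on blow-ups of the formal germ $\operatorname{Spec}k[[x]]/\hat I_\varphi$ itself, where adjacent divisors share a smooth chart. This requires an Eisenstein theorem valid in arbitrary coordinates (Proposition 4.1). A Riemann–Roch argument replaces temperateness (§3).

## 2. Weierstrass classes

We use the following standard consequences of Weierstrass division. Their proofs do not depend on the characteristic; see [DL] and [BCR2, §2].

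* Suppose a family of algebras $k[x]\subset W(x)\subset k[[x]]$ is stable under permutations of variables, satisfies $W(x,z)\cap k[[x]]=W(x)$, and is closed under Weierstrass division, including division by units. Then it is a class.
* For a Weierstrass class, $W(x)$ is Noetherian and local, with completion $k[[x]]$. By faithful flatness,
$$a,b\in W(x),\quad b\ne0,\quad a/b\in k[[x]]\ \Longrightarrow\ a/b\in W(x).\tag{1}$$
* *Finiteness theorem.* A finite $W(y,z)$-module $M$ with $\dim_kM/(y)M<\infty$ is finite over $W(y)$.

**The classes of Corollary B satisfy (a).** In both cases (BD) is clear, since the substitution at most doubles degrees. Division of convergent series is classical over the completion of $k$, and by formal uniqueness the quotient and remainder have coefficients in $k$.

Let $F(x',z)$ be $\Lambda$-bounded, with $F(0,z)=z^m+\cdots$. For suitable $h$ and $M\gg N\gg0$, the series $h^{-Nm}F(h^Mx',h^Nz)$ has coefficients in $\Lambda$ and is of the same form. Division by it takes place in $\Lambda[[x',z]]$. Rescaling the dividend in the same way shows that $\Lambda$-bounded series form a Weierstrass class. In particular they are closed under composition and implicit functions, which is the classical theorem of Eisenstein.

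**From here through §5, $k$ is algebraically closed and $W$ satisfies (a).**

**Lemma 2.1.** *Let $w\in W(z)^d$ be a system of parameters of $k[[z_1,\dots,z_d]]$. Let $b_1=1,b_2,\dots,b_N$ be polynomials forming a basis of $k[[z]]/(w)$. Every $f\in k[[z]]$ is uniquely $\sum f_j(w)b_j$ with formal series $f_j$, and $f\in W$ if and only if all $f_j\in W$. In particular, $F(w)\in W$ implies $F\in W$.*

*Proof.* The Cohen–Macaulay ring $k[[z]]$ is free over $k[[w]]$ with basis $(b_j)$. By the finiteness theorem and Nakayama's lemma, the $b_j$ generate $W(z)$ over $W(w)$. Now use uniqueness. ∎

**Lemma 2.2.** *Let $F\in k[[t,s]]$, where $s$ is one variable. Let $c\ge1$ and $0\ne h\in W(t)$. If $F(t,h(t)s^c)\in W$, then $F\in W$.*

*Proof.* Lemma 2.1, applied to $(t,s^c)$, reduces us to $c=1$. If $h$ is a unit, substitute $s/h$ for $s$. Otherwise complete $w_1=h$ by linear forms to a system of parameters $w$ of $k[[t]]$, and write $F=\sum F_j(w,s)b_j(t)$. Then $F(t,hs)=\sum F_j(w,w_1s)b_j(t)$. Lemma 2.1 and (BD) give $F_j\in W$. ∎

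## 3. Propagation along an algebraic variety

Let $L/k$ be finitely generated of transcendence degree $e$. A **point** of $L$ is the local ring $O$ of a smooth closed point of a variety with function field $L$. If $t$ is a regular system of parameters of $O$, the implicit function theorem gives $O\subset W(t)\subset\hat O$. So the subring $W_O=W(t,s)$ of $\hat O[[s]]$ does not depend on $t$.

For $f=\sum f_is^i\in L[[s]]$ and $h\in L^*$, put $f^{[h]}=\sum h^{i+1}f_is^i$.

* $f$ is **Eisenstein** if there is a finite-dimensional $k$-subspace $V\subset L$ with $f_i\in V^{i+1}$ for all $i$. Here $V^j$ is the span of the products of $j$ elements of $V$.
* $f$ is **$W$ at $O$** if $f^{[h]}\in O[[s]]\cap W_O$ for some nonzero $h\in O$.

In the second definition, $h$ may be replaced by any nonzero multiple in $O$. Hence the series that are $W$ at $O$ form an $L$-vector space. Both notions are invariant under $f\mapsto f^{[g]}$ for $g\in L^*$. By (1) and Lemma 2.2,
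$$f\in O[[s]]\text{ is }W\text{ at }O\iff f\in W_O.\tag{2}$$

**Lemma 3.1.** *For every point $O$ of $L$, there are a transcendence basis $\tau$ of $L/k$ and a local ring $S\subset L$ which dominates $O$ and is finite over $k[\tau]_{(\tau)}$.*

*Proof.* Let $v:L^*\to\mathbb Z^e$ be the lexicographic valuation defined by $\hat O=k[[t]]$. We first find $\tau_1,\dots,\tau_e\in L$ such that

* the first nonzero entry of $v(\tau_i)$ is the $i$-th, and it is positive;
* $v$ is the only extension to $L$ of its restriction to $k(\tau)$.

We use induction on $e$, the case $e=0$ being trivial. The valuation $v$ is composed of $v_1=\operatorname{ord}_{t_1}$ and the lexicographic valuation $v'$ of $L'=\operatorname{Frac}(O/t_1O)$. Lift the elements given by induction for $v'$ to $\tau_2,\dots,\tau_e\in L$, and put $F=k(\tau_2,\dots,\tau_e)$. Then $v_1$ is a place of the one-variable function field $L/F$. By Riemann–Roch there is $\tau_1\in L$ whose only zero is $v_1$.

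Let $w$ be an extension of $v|_{k(\tau)}$ to $L$. It has a coarsening above the $\tau_1$-adic valuation of $F(\tau_1)$, and this coarsening must be $v_1$. The valuation that $w$ induces on $L'$ is $v'$, by induction. So $w=v$.

Write $O=k[z_1,\dots,z_m]_{(z)}$. Since $v(z_j)>0$ and the extension is unique, the non-leading coefficients of the minimal polynomial of $z_j$ over $k(\tau)$ have positive value. Each nonzero one has the form $c\tau^a(1+A)/(1+B)$. Here $c\in k$, $A$ and $B$ are Laurent polynomials, and $a$ and all exponents in $A,B$ are lexicographically positive.

Replace $\tau_i$ by $\tau_i/\tau_{i+1}^N$ for all $i<e$, with $N$ large. These finitely many exponents then become nonzero vectors with nonnegative entries. So the coefficients lie in the maximal ideal of $R=k[\tau]_{(\tau)}$. The ring $S=R[z]$ is finite over $R$, and the $z_j$ are nilpotent modulo $(\tau)$. Thus $S$ is local and dominates $O$. ∎

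**Proposition 3.2.** *An Eisenstein series which is $W$ at one point of $L$ is $W$ at every point of $L$.*

*Proof.* We may assume that $f\in O[[s]]$ and $f=F(t,s)$ with $F\in W$. Take $\tau$, $R$ and $S$ as above. Choose a basis $(b_j)$ of $L/k(\tau)$ whose coordinate forms $\lambda_j$ map $S$ into $R$. Apply the $\lambda_j$ coefficientwise, so that $f=\sum b_j\lambda_j(f)$. It suffices to show that each $g=\lambda_j(f)$ is $W$ at every point.

*Step 1: $g\in W(\tau,s)$.* Each $t_i$ is a root of a monic polynomial $P_i\in R[T_i]$. Divide $F(T,s)$ successively by the $P_i$ in $W(\tau,T,s)$, and set $T=t$. In $\hat S[[s]]$ we obtain a finite sum
$$f=\sum_\beta F_\beta(\tau,s)\,t^\beta,\qquad F_\beta\in W.$$
Extend $\lambda_j$ linearly to $\hat S=S\otimes_Rk[[\tau]]$. Then $g=\sum F_\beta\,\lambda_j(t^\beta)\in W(\tau,s)$.

*Step 2: homogenization.* Suppose $f_i\in V^{i+1}$. Let $U\subset k(\tau)$ be the finite-dimensional space spanned by the coordinates of the elements of $V$ and by the entries of their multiplication matrices. Then $g_i\in U^{i+1}$. Replace $g$ by $g^{[h]}$, where $h\in k[\tau]$ is a common denominator for $U$. Now $g_i$ is a polynomial of degree at most $c(i+1)$, for some fixed $c\ge1$. Put
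$$G(X_0,\dots,X_e)=\sum_iX_0^{c(i+1)}g_i(X_1/X_0,\dots,X_e/X_0)\in k[[X]].$$
Then $G(s,s\tau)=s^cg(\tau,s^c)\in W$. Applying (BD) $e$ times gives $G\in W$.

*Step 3: another point $O'$.* Write $\tau_l=a_l/a_0$ with $a_0,\dots,a_e\in O'$. Then
$$s^c\,g^{[a_0^c]}(s^c)=G(a_0s,\dots,a_es)\in O'[[s]]\cap W_{O'}.$$
By Lemma 2.2, $g$ is $W$ at $O'$. ∎

## 4. Divisors of a formal germ

Let $\mathfrak p\subset k[[x]]$ be a prime ideal, and let $D=k[[x]]/\mathfrak p$ have dimension $d\ge1$ and maximal ideal $\mathfrak m$. Let $K=\operatorname{Frac}D$, and let $K_0\subset K$ be the subfield generated over $k$ by the $x_i$.

The ring $D$ is excellent. So every local ring $Q\subset K$ that is essentially of finite type over $D$ and dominates $D$ satisfies the dimension formula
$$\dim Q+\operatorname{trdeg}_k\kappa(Q)=d.\tag{3}$$

Fix general linear forms $y=(y_1,\dots,y_d)$ in $x$, and put $R=k[[y]]$. Then $D$ is finite over $R$, and **$K$ is separable over $\operatorname{Frac}R$**. Indeed, since $k$ is perfect, the Jacobian matrix of generators of $\mathfrak p$ has rank $n-d$ over $K$ (Nagata's criterion, [Ma, §30]). For general $y$, it follows that every $R$-derivation of $K$ vanishes.

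### Divisors, frames and charts

A **divisor** of $D$ is a normalized discrete valuation $\nu$ of $K$ whose ring $O_\nu$ dominates $D$ and whose residue field $L_\nu$ has transcendence degree $d-1$ over $k$.

A **model** is the normalized blow-up $Y$ of an $\mathfrak m$-primary ideal. Its closed fibre is projective over $k$ and is the support of a Cartier divisor. By (3), each component of this fibre defines a divisor of $D$.

Conversely, given $\nu$, choose $a_0,\dots,a_{d-1}\in\mathfrak m$ of equal value such that the $a_i/a_0$, $i\geq1$, have algebraically independent residues. Blow up $(a_0,\dots,a_{d-1})+\mathfrak m^N$, with $N\ge\nu(a_0)$. By (3), the centre of $\nu$ has codimension one. Taking products of ideals, we see that any finitely many divisors $\nu$ appear as components $E_\nu$ on one model.

A **frame** at $\nu$ is a tuple $(s,t_1,\dots,t_{d-1})$ in $K_0\cap O_\nu$ such that $\nu(s)=1$ and the residues of the $t_i$ form a separating transcendence basis of $L_\nu/k$. Frames exist: choose such elements in $K$, and truncate their numerators and denominators at high order. There is a unique coefficient field of $\hat O_\nu$ containing $k(t)$. So a frame gives an identification $\hat O_\nu=L_\nu[[s]]$, which we call **expansion**.

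A **chart** is a regular local ring $Q\subset K$ with residue field $k$, essentially of finite type over $D$ and dominating $D$, together with a regular system of parameters $z=(z_1,\dots,z_d)$ lying in $K_0$. The chart is **on $\nu$** if $\nu=\operatorname{ord}_{z_i}$ for some $i$. It is **good** if
$$x_1,\dots,x_n\in W(z)\subset k[[z]]=\hat Q.$$

We record three observations.

**(i)** If $(Q,z)$ is good, then $K_0\cap Q\subset W(z)$ by (1). By the inverse function theorem, goodness does not depend on the choice of $z$ in $K_0$.

**(ii)** Let $(Q,(s,t))$ be a chart on $\nu=\operatorname{ord}_s$. Then $O=Q/sQ$ is a point of $L_\nu$, and $(s,t)$ is a frame. Since $O$ is essentially étale over $k[t]$, the $s$-adic completion of $Q$ is canonically $O[[s]]$. This identification is compatible with both $\hat O_\nu=L_\nu[[s]]$ and $\hat Q=k[[t,s]]$. By (2), the chart is good exactly when the expansions of the $x_i$ are $W$ at $O$.

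**(iii)** Let $(s,t)$ be a frame at $\nu$, and let $q$ be a general closed point of $E_\nu\subset Y$. Near $q$, the element $s$ generates the ideal of $E_\nu$, and $t$ is étale on $E_\nu$. By (3), $\mathcal O_{Y,q}$ with the parameters $(s,t-t(q))$ is a chart on $\nu$. Its frame gives the same expansions as $(s,t)$.

### The Eisenstein theorem

**Proposition 4.1.** *In every frame at every divisor $\nu$, the expansion of every $f\in D$ is Eisenstein.*

*Proof.* Write $L=L_\nu$. We compare two Taylor maps.

The map $R\to R[[U]]$, $y\mapsto y+U$, extends by separability to a unique homomorphism $\rho:K\to K[[U]]$ that is the identity modulo $(U)$. Its values are $D$-bounded. For an element of $D$, this follows by applying the implicit function theorem for $D$-bounded series (§2) to its minimal polynomial. For an element of $K$, take a quotient.

Let $T=(T_0,\dots,T_{d-1})$. Again by separability, $t_i\mapsto t_i+T_i$ extends to a $k$-homomorphism $\sigma:L\to L[[T_1,\dots,T_{d-1}]]$ that is the identity modulo $(T)$. Put
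$$\sigma\Big(\sum a_is^i\Big)=\sum\sigma(a_i)(s+T_0)^i.$$
This is a local homomorphism $L[[s]]\to L[[s,T]]$, and it extends to $L((s))\to L((s))[[T]]$.

For $g\in K$ we have
$$\sigma(g)=\rho(g)\big|_{U=\sigma(y)-y}.\tag{4}$$
On $R$ this holds because both sides are local $k$-homomorphisms into $L[[s,T]]$ that agree on $y$. It extends to $K$ by uniqueness of the lifting of simple roots.

Put $G(U)=\rho(s,t)-(s,t)\in K[[U]]^d$. By (4), $G(\sigma(y)-y)=T$. So $G$ has invertible linear part, and $\sigma(y)-y=G^{-1}(T)$ is a tuple of $D$-bounded series over $K$. By (4) again, $\sigma(f)$ is $D$-bounded.

Let $\delta_i$ be the coefficient of the monomial $T_0^i$ in $\sigma(f)$. It lies in $K\cap L[[s]]=O_\nu$, and its residue is the coefficient $f_i$ of the expansion of $f$. We have shown that $h^{i+1}\delta_i\in D$ for all $i$, for some nonzero $h\in D$.

Take a model containing $E=E_\nu$. Cover $E$ by finitely many affine open sets $\operatorname{Spec}B_a$ of the model, each meeting $E$. Choose $g_a\in B_a$ with $\nu(g_a)=0$ that vanishes at least as much as $h$ along every other prime divisor of $\operatorname{Spec}B_a$. By normality, $g_a^{i+1}\delta_i\in B_a$. So $(g_a|_E)^{i+1}f_i$ is regular on $E\cap\operatorname{Spec}B_a$.

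Hence there is an effective ample Cartier divisor $H$ on the normalization $\tilde E$ such that $f_i\in H^0(\tilde E,(i+1)H)$ for all $i$. Replace $H$ by a multiple whose section ring is generated in degree one, and take $V=H^0(\tilde E,H)$. ∎

**Corollary 4.2.** *If one chart on $\nu$ is good, then every chart on $\nu$ is good.*

*Proof.* Take two charts on $\nu$, with frames $(s,t)$ and $(s',t')$, the first chart being good. Choose $q\in E_\nu$ satisfying (iii) for both frames. By (ii) and Propositions 4.1 and 3.2, the ring $\mathcal O_{Y,q}$ is good with the parameters $(s,t-t(q))$. By (i), it is good with the parameters $(s',t'-t'(q))$. The same two propositions, applied in the second frame, show that the second chart is good. ∎

In this situation we call the divisor $\nu$ **good**.

### Passing between divisors

We use two published theorems.

* *Grothendieck's connectedness theorem* [SGA2, XIII, 2.1]. If $A$ is a complete Noetherian local domain of dimension at least $3$ and $h$ is a nonunit, then the punctured spectrum of $A/hA$ is connected.
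* *Resolution of surfaces* ([Li], with embedded resolution of curves). An excellent normal two-dimensional scheme has a resolution on which the total transform of a given curve has simple normal crossings.

**Proposition 4.3.** *Any two divisors of $D$ are joined by a finite chain of divisors in which consecutive members have a common chart. Consequently, if one divisor is good, then all are.*

*Proof.* Say that two divisors *cross* if they are $\operatorname{ord}_{z_1}$ and $\operatorname{ord}_{z_2}$, where $z_1,z_2$ are regular parameters of a two-dimensional regular local ring $P\subset K$ essentially of finite type over $D$.

*Step 1: any two divisors are joined by a chain of crossings.* Take a model $Y$ containing both. Its closed fibre is connected by Zariski's connectedness theorem, because the normalization of $D$ is local.

We claim that any two components of this fibre are joined by a chain in which consecutive components meet in codimension two in $Y$. Otherwise the fibre is $Z_1\cup Z_2$, where $Z_1$ and $Z_2$ are unions of components and $Z_1\cap Z_2$ is nonempty of codimension at least three. Let $\eta$ be a generic point of $Z_1\cap Z_2$, and let $h$ be a local equation of the exceptional Cartier divisor. The punctured spectrum of $\hat{\mathcal O}_{Y,\eta}/(h)$ is then disconnected. But $\hat{\mathcal O}_{Y,\eta}$ is a domain, since $Y$ is normal and excellent. This contradicts Grothendieck's theorem.

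Now let two components meet at a point $\eta$ of codimension two. Resolve $\operatorname{Spec}\mathcal O_{Y,\eta}$ together with the curve $h=0$. The total transform is connected and has simple normal crossings. Its components define divisors of $D$, by (3). This gives the required chain.

*Step 2: making the coordinates rational in $x$.* Consider a crossing $(P,z_1,z_2)$. Choose $t_3,\dots,t_d\in P$ whose residues form a separating transcendence basis of $\kappa(P)/k$. Write $z_1,z_2,t_3,\dots,t_d$ as fractions of elements of $D$, and let $\mathcal F$ be the finite set of numerators and denominators.

Blow up the closed point of $\operatorname{Spec}P$, then the two crossings of the total transform of $z_1z_2=0$, then the four new crossings, and so on. At each stage we have a chain of divisors joining the original two. Each crossing $P'$ has residue field $\kappa(P)$, and has parameters $z_1',z_2'$ that are Laurent monomials in $z_1,z_2$.

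In $\hat P$, each element of $\mathcal F$ is a finite sum of distinct monomials multiplied by units. By the Euclidean algorithm, after finitely many stages these monomials are totally ordered by divisibility at every crossing $P'$. Each element of $\mathcal F$ is then a unit times a monomial in $P'$.

Since $\mathfrak m\subset z_1'z_2'P'$, truncating the elements of $\mathcal F$ at high order multiplies them by elements of $1+\mathfrak m_{P'}$. So at each new crossing we may take $z_1',z_2',t_3,\dots,t_d$ in $K_0$.

*Step 3: the common chart.* The ring $P'$ is the local ring of an integral $D$-scheme of finite type along a $(d-2)$-dimensional subvariety of its closed fibre. At a general closed point $q$ of this subvariety, the maximal ideal is generated by $z_1',z_2',t-t(q)$. By (3) the local ring at $q$ is regular. It is a chart on both divisors.

The last assertion follows from Corollary 4.2. ∎

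## 5. One good divisor suffices

**Theorem 5.1.** *If $D=k[[x]]/\mathfrak p$ has a good divisor, then $\mathfrak p$ is generated by $\mathfrak p\cap W(x)$.*

*Proof.* By Proposition 4.3, every divisor is good. Put
$$A=W(x)/(\mathfrak p\cap W(x))\subset D,\qquad N=[K:\operatorname{Frac}R].$$
For $f\in A$, let $\chi_f\in R[Z]$ be the characteristic polynomial of multiplication by $f$ on $K$. We claim that
$$\chi_f\in W(y)[Z].\tag{5}$$

Let $R'=R[y_2/y_1,\dots,y_d/y_1]$, and let $S'$ be its integral closure in $K$. Then $S'$ is finite over $R'$, and $\operatorname{Spec}S'$ is open in the model defined by $(y)D$. For general $a\in k^{d-1}$, put
$$w=(y_1,\ y_2/y_1-a_2,\ \dots,\ y_d/y_1-a_d).$$
By (iii) and finiteness, all the local rings $Q_j$ of $S'$ above $(w)$ are charts on divisors. So they are good. Moreover
$$S'\otimes_{R'}k[[w]]=\prod_j\hat Q_j.$$

In $\hat Q_j=k[[z]]$, both $f$ and $w$ belong to $W(z)$. By Lemma 2.1, $\hat Q_j$ has a basis over $k[[w]]$ in which multiplication by $f$ has entries in $W(w)$. The product of the characteristic polynomials of these matrices is $\chi_f$. So each coefficient $c(y)$ of $\chi_f$ satisfies
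$$c\big(w_1,\ w_1(a_2+w_2),\ \dots,\ w_1(a_d+w_d)\big)\in W.$$
By (BD) and a linear change of variables, $c\in W$. This proves (5).

Thus each $x_i$ is integral over $W(y)$. By the finiteness theorem, $A$ is finite over $W(y)$. Let $F=\operatorname{Frac}W(y)$. By (5), every element of $\operatorname{Frac}A=A\otimes_{W(y)}F$ has degree at most $N$ over $F$.

Some $k$-linear combination $\theta$ of the $x_i$ is a primitive element of $K/\operatorname{Frac}R$. It is separable of degree exactly $N$ over $F$. For any $f\in A$, the extension $F(\theta,f)/F$ is simple, because $\theta$ is separable. So it has degree at most $N$, and $f\in F(\theta)$.

Therefore $A$ is a torsion-free $W(y)$-module of rank $N$, and it embeds in $W(y)^N$. By flatness, $\hat A=A\otimes_{W(y)}R$ is torsion-free of rank $N$ over $R$. It surjects onto $D$, which also has rank $N$. So $\hat A=D$. ∎

**Lemma 5.2.** *Let $D'=k[[u]]/\mathfrak q$ be a domain, and suppose a map $\varphi$ in $W$ induces an injection $D\to D'$. If a good divisor $\mu$ of $D'$ restricts to a multiple of a divisor $\nu$ of $D$, then $\nu$ is good.*

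*Proof.* Put $d'=\dim D'$. Choose models $Y\supset E_\nu$ and $Y'\supset E_\mu$, and a frame $(s,t)$ at $\nu$. Since $O_\mu$ dominates $O_\nu$, the rational map $Y'\dashrightarrow Y$ is defined at the generic point of $E_\mu$, and it maps $E_\mu$ dominantly to $E_\nu$.

Let $q'$ be a general closed point of $E_\mu$, with image $q$. Then:

* $\mathcal O_{Y,q}$ is a chart with parameters $z=(s,t-t(q))$;
* $\mathcal O_{Y',q'}$ is a good chart, with parameters $z'$ say;
* near $q'$, the zero set of $s$ is $E_\mu$;
* the fibre of $E_\mu\dashrightarrow E_\nu$ has dimension $d'-d$ at $q'$.

So $k[[z']]/(z)$ has dimension $d'-d$. We have $x_i=\varphi_i(u)\in W(z')$, and hence $z\in W(z')^d$ by (1).

Write $x_i=X_i(z)$ with $X_i$ formal, and restrict this identity to a general $d$-dimensional linear subspace of $z'$-space. There $z$ becomes a system of parameters in $W$, and $X_i(z)\in W$. Lemma 2.1 gives $X_i\in W$. ∎

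Note that $\varphi$ need not be separable.

## 6. Proof of Theorem A

**(a) ⇒ (b), for $k$ algebraically closed.** Let $\varphi\ne0$ be regular, and let $D=k[[x]]/\hat I_\varphi\subset k[[u]]$. The divisor $\operatorname{ord}_u$ of $k[[u]]$ is good, as the chart with parameters $u_1,u_2/u_1,u_3/u_1,\dots$ shows. Since $r_1=r_2$, its restriction is a multiple of a divisor of $D$. Apply Lemma 5.2 and Theorem 5.1. The case $\varphi=0$ is trivial.

**(a) ⇒ (b), for any $k$.** Put $\bar W=W\otimes_k\bar k\subset\bar k[[x]]$. Expanding coefficients in a basis of $\bar k/k$ shows that $\bar W$ satisfies (BD).

To check Weierstrass division, it suffices to treat the local rings $W'=W\otimes_kk'$ with $k'/k$ finite. Let $F\in W'(x',z)$ be $z$-regular of order $m$. Its norm is a $z$-regular element of $W$ and is a multiple of $F$. So $W'(x',z)/(F)$ is finite over $W'(x')$. By Nakayama's lemma it is generated by $1,z,\dots,z^{m-1}$, as required.

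Passing to $\bar k$ does not decrease $r_1$ and does not increase $r_2$. So $\varphi$ remains regular. Any $f\in\hat I_\varphi$ is therefore a $\bar k[[x]]$-combination of relations lying in $\bar W$. These relations are $\bar k$-combinations of elements of $I_\varphi$. Applying a $k$-linear retraction $\bar k\to k$ to the coefficients gives $f\in I_\varphi k[[x]]$.

Thus $k[[x]]/\hat I_\varphi$ is the completion of $W(x)/I_\varphi$, which also gives $r_2=r_3$.

**(b) ⇒ (c).** We may assume $f(0)=0$. The map $\psi=(\varphi,f\circ\varphi)$ satisfies $r_2(\psi)=r_2(\varphi)$ and $r_1(\psi)\ge r_1(\varphi)$, so it is regular. Since $z-f(x)\in\hat I_\psi$, statement (b) gives $H\in I_\psi$ with $\partial H/\partial z(0)\ne0$. By the implicit function theorem, $H$ is a formal unit times $z-g(x)$, with $g\in W$. Hence $f\circ\varphi=g\circ\varphi$.

**(c) ⇒ (a).** Let $\pi$ consist of $n$ algebraically independent homogeneous polynomials. The Laurent monomials in the $\pi_i$ of degree zero show that $r_1=n$. So $\pi$ is regular and $\hat I_\pi=0$. By (c),
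$$f\circ\pi\in W\ \Longrightarrow\ f\in W.\tag{6}$$
This includes (BD).

For division we use the classical generic polynomial $P_a=z^m+a_1z^{m-1}+\dots+a_m$. Given $G\in W(x',z)$, divide formally:
$$G=Q_G(x',a,z)\,P_a+\sum_{j<m}R_{G,j}(x',a)\,z^j.\tag{7}$$
Substitute $a=a(\lambda)$, where $P_{a(\lambda)}=\prod_{i=1}^m(z-\lambda_i)$. The quotient and remainder can then be computed by successive divisions by the $z-\lambda_i$, so they lie in $W$. By (6), $Q_G$ and the $R_{G,j}$ lie in $W$.

Let $F\in W$ satisfy $F(0,z)=z^mU(z)$ with $U(0)\ne0$. The $R_{F,j}$ vanish at the origin. Differentiating (7) shows that their Jacobian matrix in $a$ at the origin is, up to ordering, triangular with diagonal entries $-U(0)$. So the equations $R_{F,j}=0$ have a solution $a(x')$ in $W$. Then $F$ is a unit of $W$ times $P_{a(x')}$. Substituting $a=a(x')$ in (7) divides any $G$ by $F$ within $W$. ∎

Corollary B follows, by §2.

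## 7. Maps defined on singular germs

For a map defined on a singular germ, a divisor of the germ takes the place of $\operatorname{ord}_u$ in the condition $r_1=r_2$.

**Theorem 7.1.** *Let $k$ be algebraically closed, and let $W$ satisfy* (a). *Let $B=W(u)/J$, with $\hat B$ a domain. Let $\varphi$ be a map in $W$, and let $\mathfrak p$ be the kernel of the induced homomorphism $k[[x]]\to\hat B$. Suppose that some divisor $\mu$ of $\hat B$ restricts to a multiple of a divisor of $k[[x]]/\mathfrak p$. Then $\mathfrak p$ is generated by the kernel of $W(x)\to B$.*

*Proof.* By Lemma 5.2 and Theorem 5.1, it suffices to show that $\mu$ is good.

As in §4, blow up an ideal primary to the maximal ideal so that the centre of $\mu$ has codimension one, but do not normalize. Then blow up the centre repeatedly until its one-dimensional local ring is $O_\mu$. This process ends, by excellence.

Each ideal blown up contains a power of $(u)$. By induction, it therefore has local generators that are rational functions of $u$. As in (iii), we obtain a chart $(Q,z)$ on $\mu$ which is a localization of $\hat B[g]$, for a finite tuple $g$ of rational functions of $u$. We may assume that $g$ vanishes at the closed point and includes $z$.

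By flatness, $\hat B[g]=B[g]\otimes_B\hat B$. Hence $k[[z]]=\hat Q$ is the quotient of $k[[u,G]]$ by an ideal generated by elements of $W(u)[G]$. The implicit function theorem expresses $u$ by series of $W(z)$. ∎

## 8. Proof of Theorem C

We use derivations that respect a given function, in the manner of Ax [Ax] and Wilkie [Wi]. For a related independence result about blow-downs of holomorphic functions, see [JKLS].

Let $f=\sum_{i+j\ge1}a_{ij}x^iy^j\in\mathbb C\{x,y\}$, where the $a_{ij}$ are algebraically independent over $\mathbb Q$ and $|a_{ij}|\le1$. Let $\mathbb K$ be the algebraically closed field of complex Puiseux series in $\varepsilon$, and let $\mathfrak n$ be the set of series of positive order, including $0$. For $h\in\mathbb C[[x_1,\dots,x_n]]$ and a point $p$ with coordinates in $\mathfrak n$, put
$$\omega(h,p)=d(h(p))-\sum_i(\partial_ih)(p)\,dp_i\ \in\ \Omega_{\mathbb K/\mathbb C}.$$

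**Lemma 8.1.** *The forms $\omega(\partial^\alpha f,p)$, for $\alpha\in\mathbb N^2$ and nonzero $p\in\mathfrak n\times\mathfrak n$, are linearly independent over $\mathbb K$.*

*Proof.* A finite relation $\sum c_{\alpha,p}\,\omega(\partial^\alpha f,p)=0$ already holds in $\Omega_{\mathbb K/k_0}$ for some finitely generated field $k_0\subset\mathbb C$. The transcendence degree of $k_0(a_{ij}:i+j<M)$ over $\mathbb Q(a_{ij}:i+j<M)$ is eventually constant in $M$. So, for large $M$, the $a_{ij}$ with $i+j\ge M$ are algebraically independent over $k_0(a_{ij}:i+j<M)$.

Hence, for each monomial $b$ of degree at least $M$, some $k_0$-derivation of $\mathbb C$ sends $f$ coefficientwise to $b$. Extend it coefficientwise to $\mathbb K$, and evaluate the relation on it. The result is
$$\sum c_{\alpha,p}\,(\partial^\alpha b)(p)=0.$$
By linearity this holds for all $b\in(x,y)^M\mathbb K[x,y]$. By the Chinese remainder theorem, such polynomials have arbitrary finite jets at finitely many nonzero points. So all $c_{\alpha,p}$ vanish. ∎

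Choose a $\mathbb K$-linear form $\ell$ on $\Omega_{\mathbb K/\mathbb C}$ that takes the value $1$ on $\omega(f,(0,\varepsilon))$ and kills all the other forms of the lemma. Define elements of $\mathbb K[[X]]$ by
$$T_ph=\sum_\alpha(\partial^\alpha h)(p)\frac{X^\alpha}{\alpha!},\qquad \Delta_ph=\sum_\alpha\ell\big(\omega(\partial^\alpha h,p)\big)\frac{X^\alpha}{\alpha!}.$$
The map $T_p$ is a ring homomorphism. The map $\Delta_p$ is $\mathbb C$-linear, kills polynomials, and satisfies
$$\Delta_p(hh')=T_ph\,\Delta_ph'+T_ph'\,\Delta_ph.$$
Put
$$W(x)=\{h\in\mathbb C\{x\}:\ \Delta_ph=0\text{ for all points }p\text{ with coordinates in }\mathfrak n\}.$$
These algebras contain the polynomials and are closed under inversion of units. They are compatible with permuting and adding variables.

**$W$ is closed under Weierstrass division.** Let $F,G\in W(x',z)$, with $F$ being $z$-regular of order $m$. Write $G=qF+\sum_{j<m}c_j(x')z^j$ with convergent $q$ and $c_j$. Fix $p'$, and put
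$$C(X',Z)=\sum_{j<m}(\Delta_{p'}c_j)Z^j.$$
For $p=(p',b)$ with $b\in\mathfrak n$, applying $\Delta_p$ gives
$$0=T_pF\cdot\Delta_pq+C(X',b+X_n).\tag{8}$$

Let $P\in\mathbb K[[X']][Z]$ be obtained by applying $T_{p'}$ to the coefficients of the Weierstrass polynomial of $F$. Then $T_pF$ is a unit times $P(X',b+X_n)$. All roots $b$ of $P(0,Z)$ lie in $\mathfrak n$, and Hensel's lemma gives
$$\mathbb K[[X']][Z]/(P)=\prod_b\mathbb K[[X',Z-b]]/(P).$$
By (8), $C$ vanishes in every factor. Since $\deg C<m=\deg P$, we get $C=0$. Then (8) gives $\Delta_pq=0$ for every $b\in\mathfrak n$. As $p'$ was arbitrary, $q$ and the $c_j$ lie in $W$. So $W$ is a Weierstrass class.

**The rank theorem fails in $W$.** Let $g(u,v)=f(u,uv)$. Each derivative of $g$ is a combination of the $(\partial^\alpha f)(u,uv)$ with polynomial coefficients. The chain rule gives
$$\omega\big(h(u,uv),p\big)=\omega\big(h,(p_1,p_1p_2)\big).$$
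The point $(p_1,p_1p_2)$ is never $(0,\varepsilon)$, and $\omega(h,0)=0$ for every $h$. Hence $g\in W$, whereas $f\notin W$ by the choice of $\ell$.

The map $\varphi=(u,uv,g)$ has $\hat I_\varphi=(z-f(x,y))$ and $r_1=r_2=2$. For any Weierstrass class in characteristic zero, $r_2=r_3$ implies that $I_\varphi$ generates $\hat I_\varphi$. This follows from the approximation theorem of [DL]; see [BCR2, Remark 1.3]. Here it would give an element of $W$ equal to a unit times $z-f$. The implicit function theorem would then give $f\in W$, a contradiction. Therefore $r_3=3$. ∎
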